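\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{introtheorem}{Theorem A}
\numberwithin{equation}{section}

\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Area}{Area}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\am}{\mathfrak{a}}

\begin{document}
\title{A two-or-infinity theorem for almost every energy level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be any smooth Hamiltonian on $\R^4$. We prove that for almost every energy, a compact level which is a rational homology sphere, and whose closed orbits are nondegenerate and of positive action, carries either infinitely many closed orbits or exactly two, both elliptic. No contact type or stability condition is imposed. This answers a question of Prasad for such levels, but not in general. The proof uses target-local Gromov compactness to cut up a plane curve of high degree, and then counts Euler characteristic.
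\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hofer, Wysocki and Zehnder \cite{HWZ} conjectured that a star-shaped energy level in $\R^4$ carries either two or infinitely many closed orbits. This was proved in \cite{CGHP} for nondegenerate levels and in \cite{CGHHL} in general; see also \cite{CDR}. These works concern Reeb flows. They produce surfaces transverse to the flow from holomorphic curves, and for this they need the uniform energy bounds which a contact form provides.

An arbitrary level has no such bounds, and the natural statements concern almost every energy. The almost existence theorem \cite{HZ,St} gives one closed orbit on almost every compact regular level. Prasad \cite{Pr} raised this to two in dimension four. He also obtained infinitely many, provided that on almost every level all elliptic orbits are Moser stable. He then asked whether, for every $H:\R^4\to\R$, almost every compact regular level has two or infinitely many closed orbits \cite[\S1.3]{Pr}.

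Here we prove this dichotomy for a large class of levels. We do not construct a transverse surface, or even a limit curve in a symplectization. Instead we follow the idea of Fish \cite{Fi} that bounds on area and genus in a region of the target give compactness in that region, whatever the curves do elsewhere.

\subsection{Statement of main result}
A \emph{closed characteristic} is a simple closed orbit on an energy level. It is \emph{nondegenerate} if no eigenvalue of its linearized return map is a root of unity, in which case it is either hyperbolic or elliptic with irrational rotation number. Its \emph{action} is the integral of the standard Liouville form; orientations are fixed in Section \ref{sec:prelim}. The main result is Theorem \ref{thm:main} below, which has the following consequence.

\begin{introtheorem}
Let $H:\R^4\to\R$ be smooth. For almost every $s\in\R$ the following holds. Let $Y$ be a compact regular component of $H^{-1}(s)$ such that
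\begin{enumerate}
\item $Y$ is a rational homology sphere,
\item every closed characteristic of $Y$ is nondegenerate,
\item every closed characteristic of $Y$ has positive action.
\end{enumerate}
Then either $Y$ has infinitely many closed characteristics, or it has exactly two. In the second case both are elliptic and their linking number is nonzero.
\end{introtheorem}

\textbf{Example 1.} Let $Y$ be star-shaped and nondegenerate, and take $H$ homogeneous away from the origin. The levels are rescalings of $Y$, so the conclusion holds for $Y$ itself. We recover the star-shaped case of \cite{CGHP}, without embedded contact homology or Franks's theorem on annulus maps.

\textbf{Example 2.} By McDuff's criterion \cite{Mc}, a level satisfying (1) is of contact type exactly when every invariant probability measure has positive action. Hypothesis (3) restricts only the closed orbits. The level may carry other invariant measures of zero or negative action, along which holomorphic curves can become arbitrarily long at little cost in area. Theorem A shows that, for almost every such level satisfying (1)--(3), one hyperbolic orbit forces infinitely many closed orbits. Unlike in \cite{Pr}, nothing is assumed about the nonlinear behavior near elliptic orbits.

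Theorem A falls short of a complete answer to Prasad's question, since we have not been able to remove hypotheses (1)--(3). The first provides linking numbers. The second lets us continue the orbits across levels and normalize them. The third bounds the multiplicity with which a holomorphic curve can follow them.

\subsection{Proof outline}
Suppose the same finite set of orbits accounts for all closed characteristics on a set of levels of positive measure. We embed the picture in $\CP^2$ and stretch a thin band of levels adiabatically, as in \cite{FH,Pr}. We then consider a curve of degree $d$ through $N=d(d+3)/2$ points of the band, placed at different levels. Its Euler characteristic is at least $-2N$. By target-local compactness, there are levels between the points at which the curve is close to covers of the closed orbits. We cut it at these levels, and also along a thin torus around each orbit.

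Linking numbers show that a point near an elliptic orbit $\gamma_1$ typically forces a component which costs at least two units of Euler characteristic. Thus $N$ such points use up the entire supply. This is an analogue for closed curves of the averaging of the $J_0$ index in \cite{CGHP}.

To exceed the supply, we let each point move along a path from $\gamma_1$ to another orbit $\gamma_2$, by an amount which depends on the curve itself. A degree argument provides a curve passing through the points that it prescribes. For this curve, nearly every point still forces a component near $\gamma_1$, and it forces an additional cost as well, unless we are in the two-orbit case. This is the contradiction.

\section{Preliminaries}\label{sec:prelim}

A compact regular component of a level bounds a compact domain. Replacing $H$ by $-H$ if needed, we assume that $H$ increases outward. Characteristics are oriented by the vector field $X_H$ with $\iota_{X_H}\omega_0=-dH$, and actions are integrals of $\lambda_0=\frac12\sum(x_i\,dy_i-y_i\,dx_i)$.

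A \emph{curve} is a pseudo-holomorphic map from a Riemann surface, possibly disconnected or with boundary, which is nonconstant on each component. Its genus is the sum of the genera of the components. We use the following form of target-local compactness.

\begin{theorem}[{\cite[Theorem 3.1]{Fi}}]\label{thm:fish}
Let $(J_\nu,g_\nu)$ be almost Hermitian structures on a manifold $M$ converging in $C^\infty$, and let $u_\nu$ be proper $J_\nu$-curves without boundary, of bounded area and genus. Let $\mathcal K\subset M$ be a compact region. After passing to a subsequence, the restrictions of the $u_\nu$ to suitable compact subsurfaces containing $u_\nu^{-1}(\mathcal K)$ converge in the Gromov sense to a compact nodal curve, whose boundary is mapped outside $\mathcal K$.
\end{theorem}

Let $Y$ be a closed oriented three-manifold, and let $a$ be the first coordinate on $\R\times Y$. Suppose $\lambda$ and $\omega$ are a one-form and a two-form on $Y$, depending on $a$, with $\lambda\wedge\omega>0$. Define $R$ by $\lambda(R)=1$ and $\iota_R\omega=0$. We call $J$ \emph{adapted} if $J\partial_a=R$ and $J$ restricts to an $\omega$-compatible complex structure on $\ker\lambda\subset TY$.

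The forms $da\wedge\lambda$ and $\omega$ are then nonnegative on complex lines, and their sum defines a Hermitian metric. The only complex line on which $\omega$ vanishes is the \emph{vertical} one, spanned by $\partial_a$ and $R$. We call $\int u^*\omega$ the \emph{transverse energy} of a curve $u$. The data are \emph{stationary} if they do not depend on $a$. In that case the vertical lines are tangent to a foliation whose leaves are the holomorphic curves $\R\times(\text{orbit of }R)$.

\begin{lemma}\label{lem:cylinders}
Suppose adapted structures on $(-\ell,\ell)\times Y$ converge in $C^\infty$ to a stationary one. Let $u_\nu$ be proper curves without boundary, of bounded genus, with $\int u_\nu^*(da\wedge\lambda)\le 2\ell L$ and with transverse energy tending to zero. Then there are finitely many closed orbits of $R$, of total $\lambda$-length at most $L$, such that along a subsequence:
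\begin{enumerate}
\item the images converge locally in the Hausdorff sense to the union of the cylinders over these orbits;
\item for generic $a_*$, the components of the slices $\{a=a_*\}$ converge smoothly to positive covers of these orbits.
\end{enumerate}
\end{lemma}

\begin{proof}
The areas are bounded, so Theorem \ref{thm:fish} applies over each compact subinterval. The limit has no transverse energy, so each nonconstant component is a holomorphic map into a leaf. Over the interior of the subinterval, its image is compact-by-closure, open and closed in the connected strip of that leaf. Hence the image is the whole strip, the orbit is closed, and the component is a branched cover. The length bound follows by integrating $da\wedge\lambda$. For (2), choose $a_*$ to avoid the images of nodes, critical points and constant components. A diagonal argument finishes the proof.
\end{proof}

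We also need a weaker conclusion without the area bound. For punctured curves of bounded topology it is a theorem of Cristofaro-Gardiner and Prasad \cite{CGP}. The local version below is proved in Section \ref{sec:saturated}, by a maximum principle in the spirit of White \cite{Wh}.

\begin{lemma}\label{lem:saturated}
Suppose adapted structures on an open set $\mathcal O\subset\R\times Y$ converge in $C^\infty$ to a stationary one. Let $u_\nu$ be proper curves in $\mathcal O$ without boundary, with transverse energy tending to zero. Then any local Hausdorff limit of their images is a union of leaves of the vertical foliation of $\mathcal O$.
\end{lemma}

The next result extends Gromov's existence theorem for plane curves \cite{Gr} to point constraints which depend on the curve. It is proved in Section \ref{sec:moving}.

\begin{proposition}\label{prop:moving}
Let $\Omega$ be a symplectic form on $\CP^2$ which is joined to a Fubini--Study form through cohomologous symplectic forms, and let $J$ be $\Omega$-compatible. Let $d\ge1$ and $N=d(d+3)/2$. Let $p_1,\dots,p_N:[0,1]\to\CP^2$ be smooth paths, let $\psi_1,\dots,\psi_N$ be two-forms, and let $\varrho:\R\to[0,1]$ be smooth. Then there is a closed $J$-curve $u$ of degree $d$ and genus at most $(d-1)(d-2)/2$ whose image contains the points
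\[
p_j\Big(\varrho\Big(\int u^*\psi_j\Big)\Big),\qquad j=1,\dots,N.
\]
\end{proposition}

Finally, we recall two results of Prasad.

\begin{theorem}[{\cite[Theorems 2 and 3]{Pr}}]\label{thm:prasad}
Let $H:\R^4\to\R$ be smooth. Almost every compact regular level carries at least two closed characteristics. Moreover, on almost every such level, no proper compact invariant set containing all the closed characteristics is locally maximal.
\end{theorem}

\section{Two or infinitely many orbits}\label{sec:main}

Let $Y_s=H^{-1}(s)$ be compact, connected and regular for $s$ near $0$. A nondegenerate closed characteristic $\gamma$ of $Y_0$ continues to a smooth family $\gamma(s)\subset Y_s$. The goal of this section is the following.

\begin{theorem}\label{thm:main}
Suppose $Y_0$ is a rational homology sphere. Let $\gamma_1,\dots,\gamma_m$, with $m\ge2$, be nondegenerate closed characteristics of $Y_0$ of positive action, with $\gamma_1$ elliptic. Let $E$ be the set of $s$ for which the $\gamma_i(s)$ are the only closed characteristics of $Y_s$. If $E$ meets every neighborhood of $0$ in positive measure, then $m=2$, the orbit $\gamma_2$ is elliptic, and $\lk(\gamma_1,\gamma_2)\ne0$.
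\end{theorem}

The set $E$ is Borel, since its complement is a countable union of compact sets.

\begin{proof}[Proof of Theorem A]
Countably many collars, each foliated by levels, contain all compact regular components. So it suffices to treat one collar. After modifying $H$ outside it, we may assume that its levels are entire level sets.

Suppose the set of levels which satisfy (1)--(3) but violate the conclusion is not null. A finite union of hyperbolic orbits is locally maximal. Hence, by Theorem \ref{thm:prasad}, we may assume that each of these levels has at least two closed characteristics, one of them elliptic.

Countably many smooth families contain all nondegenerate closed characteristics. So for some finite collection of families, the corresponding set $E$ contains a non-null set of violating levels. Almost every point of $E$ has the property that all its neighborhoods meet $E$ in positive measure. Theorem \ref{thm:main}, applied at a violating level with this property, gives a contradiction.
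\end{proof}

We prove Theorem \ref{thm:main} by contradiction, in three steps. We first construct a curve and its slices, then study its flux through tori around the orbits, and finally count Euler characteristic.

\subsection{The curve and its slices}\label{sec:curve}
Let $A_i(s)$ be the action of $\gamma_i(s)$, and put $\am=\min_iA_i(0)>0$. The derivative $A_i'(s)$ is the period, and the cylinder $\bigcup_s\gamma_i(s)$ is symplectic. By the symplectic neighborhood theorem, there are coordinates $(s,t,\zeta)$ near this cylinder, with $s=H$, $t\in\R/\Z$ and $\zeta=x+iy=|\zeta|e^{i\phi}$, in which
\begin{equation}\label{eq:normal}
\omega_0=d\big((A_i(s)-h_i)\,dt\big)+dx\wedge dy,\qquad h_i(s,t,\zeta)=O(|\zeta|^2).
\end{equation}
The characteristics are the graphs of orbits of the Hamiltonian $h_i(s,\cdot,\cdot)$. By Floquet theory, we may take the quadratic part of $h_i$ at $s=0$ to be
\begin{equation}\label{eq:floquet}
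\pi\theta_i|\zeta|^2+\mu_i\,x'y',\qquad x'+iy'=e^{-2\pi i\theta_it}\zeta .
\end{equation}
Here $\theta_i$ is irrational and $\mu_i=0$ if $\gamma_i$ is elliptic, while $\theta_i\in\{0,\frac12\}$ and $\mu_i>0$ if it is hyperbolic.

Identify the nearby levels with $Y=Y_0$, compatibly with these coordinates. Write $U_i(\rho)=\{|\zeta|<\rho\}\subset Y$ for the tube around $\gamma_i$, and call $\gamma_i$ its \emph{core}. The \emph{degree} of a cycle in a tube is $\oint dt$.

Since $Y$ is a rational homology sphere, there are rational numbers $f_i$ such that cycles $c$ in the punctured $i$-th tube satisfy $\lk(c,\gamma_i)=\oint_c(d\phi/2\pi+f_i\,dt)$. Define a symmetric matrix $Q$ by
\[
Q_{ii}=f_i+\theta_i,\qquad Q_{il}=\lk(\gamma_i,\gamma_l)\quad(i\neq l).
\]
Its only irrational entries are the $Q_{ii}$ with $\gamma_i$ elliptic. We are assuming that the conclusion of Theorem \ref{thm:main} fails. So, after renumbering $\gamma_2,\dots,\gamma_m$, one of the following holds:
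\begin{enumerate}
\item[(Q1)] $Q_{12}=0$;
\item[(Q2)] $Q_{1l}\ne0$ for some $l\ge3$;
\item[(Q3)] $m=2$, $Q_{12}\neq0$, and $\gamma_2$ is hyperbolic.
\end{enumerate}

Embed a ball containing the levels near $Y_0$ in $\CP^2$, with lines of area $\Lambda$. Fix a large integer $d$, and set
\[
N=d(d+3)/2,\qquad D=d\Lambda,\qquad L=\lceil 2D/\am\rceil .
\]
The implied constants in $O(d)$ will depend only on $Q$, $\am$ and $\Lambda$.

We next alter the symplectic form very near the orbits, so that each core has a neighborhood on which the flow is a rigid rotation. The proof is given in Section \ref{sec:model}.

\begin{proposition}\label{prop:model}
Let $\rho>0$ be sufficiently small, depending on $L$. Let $\epsilon>0$ be sufficiently small, and then let $r>0$ be sufficiently small. Then one can change $h_i$ in \eqref{eq:normal}, within $\{|s|<2\epsilon,\ |\zeta|\le r\}$, to a function $\hat h_i$ with the following properties.
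\begin{enumerate}
\item The resulting form $\Omega$ on $\CP^2$ is joined to the original one through cohomologous symplectic forms. Also $|\nabla_\zeta\hat h_i|\le C|\zeta|$, $\hat h_i=0$ on the core, and $A_i'-\partial_s\hat h_i\ge 1/C$, with $C$ independent of $\epsilon$ and $r$.
\item For $|s|\le\epsilon$, the function $\hat h_i$ is independent of $s$ on $\{|\zeta|\le r/2\}$, and equals $\pi(\theta_i+\eta_i)|\zeta|^2$ on $\{|\zeta|\le r_0\}$, where $r_0=r/10$. Here $\eta_i=0$ if $\gamma_i$ is elliptic, and $\eta_i>0$ can be taken arbitrarily small if $\gamma_i$ is hyperbolic.
\item For $|s|\le\epsilon$, the closed characteristics in $U_i(\rho)$ of degree at most $L$ are the core and, if $\gamma_i$ is hyperbolic, the \emph{satellites} $\zeta=\pm e^{2\pi i\theta_it}\zeta_i$. Here $\zeta_i$ is a constant with $r_0<|\zeta_i|<r/2$, and the satellites of $\gamma_i$ have the same action per unit degree.
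\end{enumerate}
\end{proposition}

From now on, areas, characteristics and actions refer to $\Omega$ and to its primitive $\lambda_0-\sum_i(\hat h_i-h_i)\,dt$ on the ball. In the $i$-th tube, this primitive differs by an exact form from
\begin{equation}\label{eq:primitive}
(A_i(s)-\hat h_i)\,dt+\tfrac12(x\,dy-y\,dx).
\end{equation}
We take $\rho$ and $\epsilon$ so small that a closed characteristic of degree $q$ in $U_i(\rho)$ has action at least $3q\am/4$.

On the band $\{|s|\le\epsilon\}$ write $\Omega=\omega+b\,ds\wedge\lambda$. Here $\omega$ and $\lambda$ are $s$-dependent forms on $Y$, the function $b$ is bounded below by a positive constant independent of $r$, and $\lambda=dt$ in the tubes $U_i(2\rho)$. For an integer $n$, put $a=ns$. Let $J_n$ be adapted to $(\lambda,\omega)$, using a fixed complex structure on $\ker\lambda$ which is the standard one on the $\zeta$-planes in these tubes. Then $J_n$ is $\Omega$-compatible, and we extend it compatibly to $\CP^2$. We record three properties.
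\begin{itemize}
\item Since $\Omega=\omega+(b/n)\,da\wedge\lambda$, the transverse energy of a curve in the band is at most its area.
\item In the tubes, $a+it$ is holomorphic.
\item On $\{0<|\zeta|\le r_0\}$ the closed form $\beta_i=d\phi/2\pi-(\theta_i+\eta_i)\,dt$ satisfies $2\pi\beta_i=-d\log|\zeta|\circ J_n$. In particular $\log|\zeta|$ is harmonic on curves there.
\end{itemize}

Lemma \ref{lem:crossing} below provides a constant $\hbar\in(0,\am)$ which is independent of $\epsilon$, $r$ and $n$. We take $\epsilon$ and $r$ so small that, for $|s|\le\epsilon$, the action per unit degree of the $i$-th core and of its satellites differs from $A_i(0)$ by less than $\hbar/(10L)$.

Choose disjoint closed intervals $I_1<\dots<I_{4N}$ in $(-\epsilon,\epsilon)$, and compact sets $E_k\subset E\cap\operatorname{int}I_k$ of measure at least $\mu>0$. This is done before $r$ is chosen. Choose $s_j$ between $I_{4j-2}$ and $I_{4j-1}$. Let $\chi_j(s)\ge0$ be a cutoff function which equals $1$ on the convex hull of $I_{4j-2}\cup I_{4j-1}$ and is supported strictly between $I_{4j-3}$ and $I_{4j}$.

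Near $\gamma_1$, define
\[
\tau=d\big(\vartheta(|\zeta|)\big)\wedge\beta_1 ,
\]
where $\vartheta$ increases from $0$ to $1$ within $(r_0/4,r_0/2)$. This form is nonnegative on complex lines. Let $\delta$ be the least positive value of $(Qz)_1$ for $z\in\Z^m$ with all $|z_i|\le L$. Choose $\varrho:\R\to[0,1]$ with $\varrho(0)=0$ and $\varrho=1$ on $[\delta,\infty)$.

Finally, choose a path $p:[0,1]\to Y$ which avoids all cores and satellites, from a point of $\partial U_1(r_0/2)$ to a point of $\partial U_2(r_0/2)$. Proposition \ref{prop:moving} gives a closed $J_n$-curve $u:S\to\CP^2$ of degree $d$ which passes through the points
\begin{equation}\label{eq:points}
P_j=\big(s_j,\,p(\varrho(M_j))\big),\qquad M_j=\int_S u^*(\chi_j\tau)\ge0 .
\end{equation}
Its area is $D$, it has at most $d$ components, and
\begin{equation}\label{eq:supply}
-\chi(S)\le d^2-3d\le 2N.
\end{equation}
We now let $n\to\infty$ along a subsequence, with everything else fixed.

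\begin{lemma}\label{lem:slices}
If $r$ was chosen small enough, then each $I_k$ contains a regular value $\sigma_k=\sigma_k(n)$ of $s\circ u$ with the following properties. The loops forming the slice $\{s=\sigma_k\}$ converge smoothly to positive covers of cores and satellites, of total degree at most $L$. The part of the curve within $a$-distance $1$ of the slice converges to these orbits in the Hausdorff sense.
\end{lemma}

\begin{proof}
At least $n\mu$ of the intervals $[l,l+1]$, $l\in\Z$, meet $nE_k$. For one of them, the part of $u$ with $l-3<a<l+4$ has area at most $7D/(n\mu)$. Its transverse energy therefore tends to zero. Also, $\int da\wedge\lambda$ over it is bounded by a constant $L'$ independent of $n$ and $r$.

After translating in $a$, the structures converge to the stationary one of a level in $E_k$. Lemma \ref{lem:cylinders} gives a slice with $l<a<l+1$ which converges to closed characteristics of that level, of length at most $L'$.

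Each of these meets some closed tube $\{|\zeta|\le r\}$. Indeed, otherwise it would be a closed characteristic for $\omega_0$ other than the $\gamma_i(s)$, contrary to the definition of $E$. If $re^{CL'}<\rho$, then Gronwall's inequality shows that it lies in $U_i(\rho)$. So each loop of degree $q$ has action at least $q\am/2$.

By Stokes' theorem, the total action of the slice is the area of the part of $u$ which it encloses, and this is at most $D$. Hence the total degree is at most $L$, and Proposition \ref{prop:model}(3) applies.
\end{proof}

In what follows, a \emph{loop} is a component of one of these $4N$ slices. A \emph{piece} is a component of $u^{-1}\{\sigma_k\le s\le\sigma_{k+1}\}$. No piece is closed, because $\Omega$ is exact on the band. For a piece $P$, let $z(P)\in\Z^m$ record the degree of $\partial P$ in each tube. Stokes' theorem and our choices give
\begin{equation}\label{eq:area}
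|z_i(P)|\le L,\qquad \Big|\Area(P)-\sum_i A_i(0)\,z_i(P)\Big|<\hbar/2 .
\end{equation}
The same holds for any subsurface of the band bounded by loops of two slices.

\subsection{Flux through the tori}
Choose a radius $r_*\in(r_0/2,r_0)$ such that $u$ is transverse to each hypersurface $T_i=[-\epsilon,\epsilon]\times\partial U_i(r_*)$. We refer to the $T_i$ as the \emph{tori}. For large $n$, the loops near the cores are closer to them than $r_0/4$, and closer than the path $p$. The maximum principle for $\log|\zeta|$ then gives:
\begin{enumerate}
\item[$(*)$] A piece which meets the support of $\tau$ meets $T_1$. A piece containing a point $P_j$ that lies inside $T_i$ meets $T_i$.
\end{enumerate}

Let $S'=u^{-1}\{\sigma_1\le s\le\sigma_{4N}\}$. The components of the part of $S'$ inside the tori will be called \emph{inner components}; we do not cut these along slices. Cut the rest of $S'$ along all loops, and call the resulting compact connected surfaces \emph{outer components}.

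Each outer component $O$ lies in a single piece. It is bounded by $b^T(O)$ circles on the tori and $b^S(O)$ loops near satellites. Let $z_i(O)$ be the degree of $\partial O$ in the $i$-th tube, and let $z_i^T(O)$ be the contribution of the circles on $T_i$. Define the \emph{flux}
\[
F_i(O)=-\oint_{\partial O\cap T_i}\beta_i .
\]

\begin{lemma}\label{lem:flux}
\begin{enumerate}
\item $F_i(O)\ge0$, with strict inequality exactly when $O$ meets $T_i$. Moreover
\begin{equation}\label{eq:flux}
F_i(O)=(Qz(O))_i+\eta_i\,z_i^T(O).
\end{equation}
\item $\sum_OF_i(O)=O(d)$, and there are $O(d)$ inner components.
\item If a piece $P$ meets $T_1$, then $\int_Pu^*\tau\ge\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Orient a circle of $u^{-1}(T_i)$ as boundary of the inner side. Along it, $2\pi\beta_i$ is the outward normal derivative of $\log|\zeta|$, which is positive. This gives the first assertion.

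The projection of $O$ to $Y$ misses $\gamma_i$, so $\lk(\partial O,\gamma_i)=0$. The part of $\partial O$ in the $l$-th tube, for $l\ne i$, contributes $Q_{il}z_l$ to this linking number. Along a loop near a satellite of $\gamma_i$ we have $\oint d\phi/2\pi=\theta_i\oint dt$. So the part in the $i$-th tube contributes $Q_{ii}z_i+\eta_iz_i^T-F_i(O)$. This proves \eqref{eq:flux}.

The boundary of an inner component has total degree zero, and loops on intermediate slices cancel in pairs. Hence $\sum_Oz_i(O)$ and $\sum_Oz_i^T(O)$ are differences of degrees on the first and last slices, and so are at most $L$ in absolute value. Summing \eqref{eq:flux} gives the flux bound.

At most $2L$ inner components meet the first or last slice. Any other inner component $K$ has nonempty boundary, all of it on one torus $T_i$. Then $\oint_{\partial K}\beta_i=\oint_{\partial K}d\phi/2\pi$ is a positive integer. The flux bound therefore bounds the number of such $K$.

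For (3), Stokes' theorem gives $\int_Pu^*\tau=\sum_{O\subset P}F_1(O)$, which is positive. By \eqref{eq:flux} and $\eta_1=0$, it equals $(Qz(P))_1$. By \eqref{eq:area}, it is therefore at least $\delta$.
\end{proof}

Call an outer component \emph{exceptional} if it is of one of the following types:
\begin{enumerate}
\item[(E1)] it meets no torus, and all its boundary loops lie on one slice;
\item[(E2)] it meets $T_1$ and no other torus;
\item[(E3)] it is an annulus with one boundary circle on $T_1$ and the other on $T_2$.
\end{enumerate}

\begin{lemma}\label{lem:exceptional}
There are $O(d)$ exceptional components.
\end{lemma}

\begin{proof}
A component of type (E1) has area at least $\am/2$, so there are $O(d)$ of these. For the other two types it suffices, by Lemma \ref{lem:flux}(2), to bound $F_1+F_2$ below by a positive constant depending only on $Q$.

For type (E2), equation \eqref{eq:flux} shows that $z(O)$ lies in the group $\Gamma$ of all $z\in\Z^m$ such that
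\[
z_l=0\ \text{ for elliptic }\gamma_l\neq\gamma_1,\qquad (Qz)_l=0\ \text{ for hyperbolic }\gamma_l .
\]
For $z,z'\in\Gamma$, the symmetry of $Q$ gives $z_1'(Qz)_1=z_1(Qz')_1$. If some $z'\in\Gamma$ has $z_1'\ne0$, it follows that $(Qz)_1$ is an integer multiple of $(Qz')_1/z_1'$ for all $z\in\Gamma$. Otherwise, $(Qz)_1$ is an integer combination of the rational numbers $Q_{1l}$, $l\ge2$. In both cases the positive number $F_1(O)=(Qz(O))_1$ lies in a fixed cyclic subgroup of $\R$, and so is bounded below.

For type (E3) we have $z_l=0$ and $(Qz)_l=0$ for $l\ge3$, and $F_1=Q_{11}z_1+Q_{12}z_2>0$. Under (Q1), $F_1\in Q_{11}\Z$. Under (Q2), we have $z_1=-Q_{l2}z_2/Q_{l1}$, so again $F_1$ lies in a fixed cyclic group.

Under (Q3), the determinant $Q_{11}Q_{22}-Q_{12}^2$ is nonzero, because $Q_{11}$ is irrational, $Q_{22}$ is rational, and $Q_{12}$ is rational and nonzero. For small $\eta_2$, the linear map $(z_1,z_2)\mapsto(F_1,F_2)$ thus has uniformly bounded inverse. Since $z$ is a nonzero integer vector, $F_1+F_2$ is bounded below.
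\end{proof}

\subsection{Counting Euler characteristic}
Define the \emph{cost} of an outer component by
\[
\kappa(O)=-\chi(O)+b^T(O)=2\operatorname{genus}(O)-2+2b^T(O)+b^S(O).
\]
An inner component $K$ with $b$ boundary circles on a torus has $-\chi(K)\ge b-2$. The part of $S$ outside $S'$ has at most $d+2L$ components. So \eqref{eq:supply} and Lemma \ref{lem:flux}(2) give
\begin{equation}\label{eq:budget}
\sum_O\kappa(O)\le 2N+O(d).
\end{equation}

A \emph{rung} is an outer component which is an annulus bounded by two loops on different slices. Rungs cost nothing, so they need separate treatment. The following two lemmas are proved in Section \ref{sec:rungs}. The first is a crossing energy estimate of the kind introduced by Ginzburg and G\"urel \cite{GG}.

\begin{lemma}\label{lem:crossing}
Given $\rho$, there is $\hbar\in(0,\am)$ with the following property. If $\epsilon$ and $r$ are sufficiently small and $n$ is sufficiently large, then every rung of area less than $\hbar$ lies over a single tube $U_i(\rho/2)$.
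\end{lemma}

\begin{lemma}\label{lem:confined}
For large $n$, no rung lying over a single tube $U_i(\rho/2)$ contains any of the points $P_j$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $B_j=u^{-1}\{\sigma_{4j-3}\le s\le\sigma_{4j}\}$. Let $\Pi_j\subset B_j$ be a piece through $P_j$, so that $\chi_j=1$ on $\Pi_j$. Call $j$ \emph{regular} if $B_j$ contains no exceptional component and $\Area(\Pi_j)<\am/2$. The $B_j$ are disjoint, so all but $O(d)$ indices are regular.

\emph{Step 1: each regular index costs two.} We claim that $M_j>0$. If not, then \eqref{eq:points} places $P_j$ over $p(0)$. By $(*)$, the piece $\Pi_j$ then meets $T_1$, and Lemma \ref{lem:flux}(3) gives $M_j\ge\delta$, a contradiction.

So, again by $(*)$, some outer component $O_j\subset B_j$ meets $T_1$. Fix one for each regular $j$. It is not of type (E2), so $b^T(O_j)\ge2$. Define the \emph{excess} by $\kappa'(O_j)=\kappa(O_j)-2$, and $\kappa'(O)=\kappa(O)$ for all other outer components. The excess is nonnegative, except on discs of type (E1), where it is $-1$. Hence \eqref{eq:budget} gives
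\begin{equation}\label{eq:excess}
\sum_O|\kappa'(O)|=O(d).
\end{equation}

\emph{Step 2: there are $O(d)$ rungs of area at least $\hbar$.} Let $O$ be an outer component which is not a rung. If $O$ meets a torus, then $b^S(O)\le\kappa'(O)$. If $O$ is of type (E1), then $b^S(O)\le\kappa'(O)+2$. Otherwise $O$ has positive genus or at least three boundary loops, and $b^S(O)\le3\kappa'(O)$. By \eqref{eq:excess}, these components have $O(d)$ boundary loops in total.

Glue the rungs along common loops into maximal chains. Each chain begins on the first slice or at one of the loops just counted. So there are $O(d)$ chains.

Consider a subchain containing $m$ rungs of area at least $\hbar$. Among the lower loops of these rungs and the upper loop of the last, two lie in the same tube. The annulus between these two has area at least $\hbar$. By \eqref{eq:area} its two boundary degrees differ, and so its area is at least $\am/2$. Thus the number of rungs of area at least $\hbar$ is at most $m$ times the sum of $2D/\am$ and the number of chains.

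\emph{Step 3: for regular $j$, the piece $\Pi_j$ contains a component of positive excess or a rung of area at least $\hbar$.} There are three cases.

Suppose first that $\Pi_j$ meets $T_1$. Then $M_j\ge\delta$, so $P_j$ lies over $p(1)$, and $\Pi_j$ meets $T_2$ by $(*)$. As $\Pi_j$ is connected and meets both tori, some outer component $O\subset\Pi_j$ which meets $T_2$ is not a disc. If $O\ne O_j$, then $\kappa'(O)\ge1$. If $O=O_j$, then $O$ meets $T_1$ and $T_2$ and is not of type (E3), so $\kappa(O)\ge3$.

Suppose next that $\Pi_j$ misses $T_1$ but meets some other $T_i$. Then $O_j\not\subset\Pi_j$. Assume that all outer components of $\Pi_j$ which meet $T_i$ are discs. Then $\Pi_j$ consists of these discs and of parts inside $T_i$. So $z_l(\Pi_j)=0$ for $l\ne i$, and \eqref{eq:flux} gives
\[
0<\sum_{O\subset\Pi_j}F_i(O)=(Q_{ii}+\eta_i)\,z_i(\Pi_j).
\]
Hence $z_i(\Pi_j)\ne0$, and \eqref{eq:area} forces $\Area(\Pi_j)\ge\am/2$. This contradicts regularity. So one of these components is not a disc, and it has positive excess.

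Suppose finally that $\Pi_j$ meets no torus. By $(*)$ it is an outer component, and it is not of type (E1). So it has positive excess or is a rung. In the latter case its area is at least $\hbar$, by Lemmas \ref{lem:crossing} and \ref{lem:confined}.

By Step 3, Step 2 and \eqref{eq:excess}, there are only $O(d)$ regular indices. Thus $N=O(d)$, which is false for large $d$.
\end{proof}

\section{Proofs}

We now prove the statements which were deferred.

\subsection{Proof of Lemma \ref{lem:saturated}}\label{sec:saturated}
Let $X$ be the limit, and suppose it is not a union of leaves. Then there is a flow box with coordinates $(z,w)$, in which the leaves are $\{w=\text{const}\}$ with holomorphic coordinate $z$, such that $X$ meets $\{w=0\}$ but does not contain it.

Choose $(z_0,0)\notin X$ having a unique nearest point $(z_1,0)$ in $X\cap\{w=0\}$, in the interior of the box. Let $B$ be a small closed ball around $(z_1,0)$ on which $z\neq z_0$, and put
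\[
\Psi=|z-z_0|^{-2}-K|w|^2 .
\]
For large $K$ there is a constant $c$ with $\Psi<c$ on $X\cap\partial B$ and $\Psi(z_1,0)>c$. So for large $\nu$, the function $f=\max(\Psi-c,0)$ has compact support on the part of $u_\nu$ inside $B$.

The function $\Psi$ is strictly subharmonic on each leaf in $B$, and $\omega$ is positive on every nonvertical complex line. By compactness there are $c_1,C_1>0$ such that, for large $\nu$,
\[
dd^c\Psi\ge c_1\,d\!\Area-C_1\,\omega
\]
on every $J_\nu$-complex line over $B$. Here $d^cf=-df\circ J_\nu$ and area is measured in the Hermitian metric. Integrating over the part of $u_\nu$ inside $B$,
\[
0=\int dd^c(f^3)\ge3\int f^2\,dd^c\Psi\ge 3c_1\int f^2\,d\!\Area-3C_1\int f^2\omega .
\]
Hence $\int f^2\,d\!\Area\to0$. But the curves pass arbitrarily near $(z_1,0)$, where $f>0$, so monotonicity of area bounds this integral below. This is a contradiction. \qed

\subsection{Proof of Proposition \ref{prop:moving}}\label{sec:moving}
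We use Gromov compactness and the following standard facts; see \cite{MS} and \cite[Chapter 2]{We}.
\begin{itemize}
\item A connected simple curve of degree $e$ has genus $g\le(e-1)(e-2)/2$, with equality exactly when it is embedded.
\item For a generic path $J_v$ of tame structures, the tuples $(v,u_1,\dots,u_k)$ of distinct connected simple $J_v$-curves, of degrees $e_i$ and genera $g_i$, form a manifold of dimension $1+\sum_i2(3e_i+g_i-1)$.
\end{itemize}
Together they show that this dimension is at most $1+\sum_ie_i(e_i+3)$, with equality only if all $u_i$ are embedded.

Choose a path $J_v$, $v\in[0,1]$, tamed by the given path of symplectic forms. Take it to start at the standard complex structure, to be generic for $v>0$, and to end near $J$. For $G_1,\dots,G_N\in U(3)$ near the identity, consider pairs $(v,u)$ such that $u$ is a $J_v$-curve of degree $d$ and genus at most $(d-1)(d-2)/2$ through the points
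\begin{equation}\label{eq:homotopy}
G_j\cdot p_j\Big(v\,\varrho\Big(\int u^*\psi_j\Big)\Big),\qquad j=1,\dots,N.
\end{equation}

Every such $u$ covers distinct simple curves $u_i$ with multiplicities $m_i$, where $\sum m_ie_i=d$. The integral $\int u^*\psi_j=\sum m_i\int u_i^*\psi_j$ is a smooth function on the corresponding manifold of tuples. Since $U(3)$ acts transitively, Sard's theorem shows that for generic $(G_j)$ the conditions \eqref{eq:homotopy} are transverse on each of these countably many manifolds, after marked points are added. They lower the dimension by $2N=d(d+3)$.

Unless $u$ is a single embedded curve of degree $d$, we have $\sum_i2(3e_i+g_i-1)\le d(d+3)-2$. So for $v>0$ all solutions are connected embedded curves of maximal genus, and they form a one-manifold.

At $v=0$ the points are generic and do not depend on $u$. Exactly one algebraic curve of degree $d$ passes through them, and it is smooth. It is a nondegenerate solution. Indeed, its normal bundle $\mathcal O(d)$ has vanishing $H^1$, and its sections are restrictions of homogeneous polynomials of degree $d$, so none vanishes at all $N$ points except zero. Thus the solution space has exactly one boundary point with $v=0$.

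The conditions \eqref{eq:homotopy} are closed under Gromov convergence. A limit of solutions is therefore a solution, and hence an embedded curve of maximal genus, so the convergence is smooth. Thus the solution space is compact. A compact one-manifold cannot have exactly one boundary point, so there is a solution with $v=1$. Now let $J_1\to J$ and $G_j\to1$, apply Gromov compactness once more, and discard constant components. \qed

\subsection{Proof of Proposition \ref{prop:model}}\label{sec:model}
Drop the index $i$, and let $h_0$ be the quadratic form \eqref{eq:floquet}. Let $\chi$ be a cutoff function equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$, and put
\[
h_1=h_0+\chi(|\zeta|/r)(h-h_0).
\]
On $U(\rho)$, for $|s|\le2\epsilon$, we have
\begin{equation}\label{eq:close}
|\nabla_\zeta(h_1-h_0)|\le C(\epsilon+\rho)|\zeta| ,
\end{equation}
with $C$ independent of $r$.

In the elliptic case take $\hat h=h_1$. By \eqref{eq:close}, an orbit in $U(\rho)$ satisfies $|\zeta(q)-e^{2\pi iq\theta}\zeta(0)|\le C_L(\epsilon+\rho)|\zeta(0)|$ for $q\le L$. Since $\theta$ is irrational, for small $\epsilon$ and $\rho$ the core is the only closed orbit of degree at most $L$.

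In the hyperbolic case write $x'+iy'=r\sqrt\sigma\,e^{i\phi'}$. On $\{|\zeta|\le r/2\}$, replace the term $\mu x'y'$ of $h_1$ by the even function
\[
k=\mu r^2\Big(\tfrac12w(\sigma)\sin2\phi'+\eta\,c(\sigma)\Big).
\]
Here $w=0$ on $[0,\frac1{100}]$, $w'>0$ on $(\frac1{100},\infty)$, $w''>0$ just to the right of $\frac1{100}$, and $w(\sigma)=\sigma$ for $\sigma\ge\frac1{10}$. Also $c(\sigma)=\sigma$ for $\sigma\le\frac18$, and $c=0$ for $\sigma\ge\frac15$. Call the result $\hat h$. It satisfies (2), with $\eta_i=\mu\eta/\pi$.

When $\eta=0$, the derivative of $y'^2-x'^2$ along orbits in $\{|\zeta|\le r/2\}$ is
\[
2\mu r^2\big(w\cos^22\phi'+\sigma w'\sin^22\phi'\big).
\]
This is positive outside the disc $\Delta=\{\sigma\le\frac1{100}\}$. By \eqref{eq:close}, the derivative is also positive on the rest of the tube. So all closed orbits lie in $\Delta$.

By compactness, for small $\eta>0$ the closed orbits of degree at most $L$ lie in an arbitrarily small neighborhood of $\Delta$. There the Hessian of $k$ is arbitrarily small. A nonconstant periodic orbit of a vector field with Lipschitz constant $\ell$ has period at least $2\pi/\ell$ \cite{Yo}. So in the rotating frame $(x',y')$ these orbits are critical points of $k$.

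The critical points near $\Delta$ are the origin and the two points with $\sin2\phi'=-1$ and $w'(\sigma)=2\eta$. The latter are the satellites. They have the same action per unit degree, because $k$ is even. This proves (3).

Finally, $\hat h-h=O(r^2)$. Cut off this difference in $s$, over $\epsilon\le|s|\le2\epsilon$. If $r$ is small compared to $\epsilon$, then $A'-\partial_s\hat h$ is bounded below by a positive constant, and the same holds along the segment from $h$ to $\hat h$. This is the condition for the form \eqref{eq:normal} to be symplectic, and (1) follows. \qed

\subsection{Proofs of Lemmas \ref{lem:crossing} and \ref{lem:confined}}\label{sec:rungs}

\begin{proof}[Proof of Lemma \ref{lem:crossing}]
Suppose not. Then there is a sequence of rungs $O$, with $\epsilon,r\to0$, $n\to\infty$ and area tending to zero, whose lower loops lie in a hyperbolic tube $U_i(\rho/4)$ and which leave $U_i(\rho/2)$. Their upper loops lie in $\bigcup_lU_l(\rho/4)$.

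Let $P$ minimize $a$ among the points of $O$ outside $U_i(\rho/2)$. This set contains interior points of $O$, so $P$ is lower than the upper loop. Since $a$ is harmonic in the other tubes, the maximum principle lets us choose $P$ outside all $U_l(\rho)$ with $l\ne i$.

Translate so that $a(P)=0$, and pass to a subsequence along which $P\to P_\infty$. Near $P_\infty$ the curves have no boundary, the symplectic form has not been modified, and the structures converge smoothly to the stationary one of $Y_0$. By Lemma \ref{lem:saturated}, a Hausdorff limit of the curves contains a neighborhood of $P_\infty$ in its leaf.

This neighborhood contains a point with $a<0$ lying outside the closure of $U_i(\rho/2)$. This is clear unless $P_\infty$ lies over $\partial U_i(\rho/2)$. In that case it holds because, by \eqref{eq:floquet}, the function $|\zeta|^2$ is strictly convex along the characteristics there, for small $\rho$. So $O$ has points outside $U_i(\rho/2)$ which are lower than $P$, a contradiction.
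\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:confined}]
Suppose there are such rungs $O$ for a sequence $n\to\infty$. The two loops of $O$ have the same degree $q\le L$. The integral of $da\wedge dt\ge0$ over the part of $O$ in any unit interval of $a$ is then at most $L$.

We claim there is $c>0$, independent of $n$, with the following property. If $O$ has a point at height $a_0$ which lies in $\{|\zeta|\ge r/2\}$ or equals $P_j$, then the part of $O$ with $|a-a_0|<1$ has transverse energy at least $c$.

By Lemma \ref{lem:slices}, such a point is at $a$-distance at least $1$ from $\partial O$ for large $n$. If the claim failed, Lemma \ref{lem:cylinders} would give a closed characteristic in $U_i(\rho)$, of degree at most $L$, meeting $\{|\zeta|\ge r/2\}$ or the path $p$. This contradicts Proposition \ref{prop:model}(3).

It follows that the number of intervals $[l,l+1]$, $l\in\Z$, over which $O$ meets $\{|\zeta|\ge r/2\}$ is at most $3D/c$. In the tube,
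\[
\omega=d\big(\tfrac12(x\,dy-y\,dx)-\hat h_i\,dt\big)+\tfrac1n\,\partial_s\hat h_i\,da\wedge dt .
\]
The integral of the first term over $O$ tends to zero, since the two loops converge to covers of satellites with the same degree and the same action per unit degree. The second term vanishes on $\{|\zeta|\le r/2\}$, so its integral is $O(1/n)$. Thus the transverse energy of $O$ tends to zero. This contradicts the claim at the point $P_j$.
\end{proof}

\end{document}
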